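\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\MC}{\textsc{Multicut}}
\newcommand{\ULC}{\textsc{Unique Label Cover}}
\newcommand{\GFES}{\textsc{Group Feedback Edge Set}}

\title{Beyond region growing: sublogarithmic approximation\\ for Multicut and Unique Label Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the logarithmic approximation ratio given by region growing can be beaten for \MC{} in general weighted graphs. For every $\delta>0$, we give a $(\delta\log n)$-approximation in quasi-polynomial time, and an $O_\delta(\sqrt{\log n})$-approximation in time $2^{O(n^\delta)}$. Hence \MC{} is not NP-hard to approximate within $\Omega(\log n)$ unless NP has quasi-polynomial algorithms, nor within $\omega(\sqrt{\log n})$ unless NP has subexponential algorithms.
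The algorithm consists of two steps. We first show that any solution to the standard semidefinite relaxation can be cut, for less than the price of region growing, into pieces that lie close to subspaces of small dimension. The pieces come from a local search that enforces a logarithmic Sobolev inequality. On each piece, a local LP then either rounds the solution at constant loss or certifies a cutting plane.
The same decomposition gives a polynomial-time $(\log nq)^{3/4+o(1)}$-approximation for the edge-deletion version of \ULC{} with $q$ labels, and thus for \GFES{} over groups of order $q$.
\end{abstract}

\section{Introduction}

Many graph separation problems are approximated by one and the same method. We solve an LP-relaxation, read the solution as a metric, and repeatedly cut out a ball whose boundary is cheap compared to its volume. This is the \emph{region growing} technique of Leighton and Rao~\cite{LR}. Garg, Vazirani and Yannakakis~\cite{GVY} used it for an $O(\log n)$-approximation of \MC, and Gupta and Talwar~\cite{GT} obtained the same ratio for \ULC. Lee and Wahlstr\"om~\cite{LW} showed that it gives a logarithmic ratio for hitting the unbalanced cycles of any biased graph, and in particular of any group-labelled graph.

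For \textsc{Sparsest Cut}, the ratio was improved to $O(\sqrt{\log n})$ by Arora, Rao and Vazirani~\cite{ARV}. The improvement extends to problems with two labels, such as \textsc{Min UnCut}~\cite{ACMM}, and gives $O(\sqrt{\log n\log q})$ for $q$ labels~\cite{CMM}, which is logarithmic again when $q=n^{\Omega(1)}$. For \MC, the corresponding semidefinite relaxation has an integrality gap of $\Omega(\log n)$~\cite{ACMM}. The known lower bounds are much weaker. Constant factors are ruled out for \MC{} under the Unique Games Conjecture~\cite{CKKRS}, and a recent preprint~\cite{OAI} shows them NP-hard for \textsc{Min UnCut}. This has left open whether \MC, like \textsc{Set Cover}, has an approximation threshold of order $\log n$.

In this paper we show that it does not, unless NP has quasi-polynomial algorithms.

\paragraph{The problems.}
Let $G=(V,E)$ be a loopless graph on $n$ vertices with positive integer edge costs $c_e$. In \MC, we are also given a set of vertex pairs, which we call \emph{conflicts}. The task is to partition $V$ into conflict-free sets, minimising the cost of the edges between parts.

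In \ULC{} (also known as \textsc{Unique Games}), we are given an alphabet $\Sigma$ of size $q$ and a permutation $\pi_{uv}$ of $\Sigma$ for every edge $uv$. The task is to find a labelling $a\colon V\to\Sigma$ minimising the cost of the edges with $a(v)\ne\pi_{uv}(a(u))$. If $\Sigma$ is a group and each $\pi_{uv}$ is a right multiplication, this is \GFES, the edge-deletion version of the main example in~\cite{LW}.

\paragraph{Our approach.}
Region growing produces pieces that lie close to a \emph{point}. We only ask that the vectors of each piece, in the semidefinite relaxation, lie close to a \emph{subspace}. We show that allowing dimension $(\log n)^{O(R)}$ reduces the price of the decomposition from $O(\log n)$ to $O(\log n/\sqrt R)$. To find a piece, we reweight the vertices so as to decrease a combination of energy and entropy. Once this search stops, the reweighted graph has few relevant eigenfunctions of low energy, and the vectors are approximately described by these eigenfunctions.

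Low dimension does not remove the integrality gap, but it lets us enumerate the sets that are close to the subspace. Given a rough guess for a conflict-free set, a \emph{local LP} recovers a conflict-free set with a comparable boundary. This LP plays the role that the rooted LP plays in~\cite{LW}. If every guess fails, we have proved a linear inequality that cuts off the current solution.

The closest earlier work is that of Arora, Barak and Steurer~\cite{ABS}, who combine a decomposition into pieces with $n^{\varepsilon}$ small eigenvalues with the subspace enumeration of Kolla and Tulsiani (see~\cite{Kolla}). We follow their outline. Their algorithms, including one for \MC, take subexponential time and delete a fraction of the edges that is a fixed power of the optimal fraction, so they do not bound the approximation ratio. Our main new ingredient is the decomposition, which has a multiplicative cost guarantee and reaches polylogarithmic dimension.

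\paragraph{Results and applications.}
Our main result is the following trade-off. The $O^*$-notation hides factors polynomial in the input size.

\begin{theorem}\label{thm:mc}
For $1\le R\le\ln n$, \MC{} has a deterministic $O(\log n/\sqrt R)$-approximation with running time $O^*\big(\exp((2\ln n/R)^{O(R)})\big)$.
\end{theorem}

\begin{theorem}\label{thm:ulc}
The same bounds hold for \ULC, with $nq$ in place of $n$, for a randomised algorithm and its expected cost.
\end{theorem}

Three choices of $R$ in Theorem~\ref{thm:mc} are worth recording. Let $\delta>0$ and $0<\gamma<1/2$ be constants.
\begin{itemize}
\item With $R=\Theta(\delta^{-2})$, the ratio is $\delta\log n$ and the time is quasi-polynomial. Thus no ratio $\Omega(\log n)$ is NP-hard, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$.
\item With $R=\ln^{2\gamma}n$, the ratio is $O(\log^{1-\gamma}n)$ and the time is $O^*(\exp\exp(\log^{2\gamma+o(1)}n))$.
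\item With $R$ a small multiple of $\ln n$, the ratio is $O_\delta(\sqrt{\log n})$ and the time is $O^*(2^{n^\delta})$. Thus no ratio $\omega(\sqrt{\log n})$ is NP-hard, unless $\mathrm{NP}\subseteq\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$.
\end{itemize}
To our knowledge, no $o(\log n)$-approximation was previously known even in time $2^{n^{0.99}}$. The statements carry over to weighted \textsc{Correlation Clustering} in general graphs, which is equivalent to \MC{} for approximation~\cite{DEFI}.

\paragraph{Additional results: Polynomial time.}
For \ULC, the enumeration can be avoided.

\begin{theorem}\label{thm:poly}
Let $N=nq$. \ULC{} has a randomised polynomial-time approximation with expected ratio $O\big((\log N)^{3/4}(\log\log N)^{1/4}\big)$.
\end{theorem}

For alphabets and groups of polynomial size, this improves on the logarithmic bounds of~\cite{GT,CMM,LW}. Our results do have limits. The improvement for \MC{} takes superpolynomial time. All results concern edge deletion, and the ratios depend on the size of the graph, whereas those of~\cite{GVY,LW} can be expressed in the number of conflicts or the solution size.

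\paragraph{Preliminaries.}
We write $\delta(S)$ for the set of edges with exactly one end in $S$. Throughout, $N$ bounds the number of vertices, $L=\ln N$, and $1\le R\le L$. We assume $N\ge200^2$, since smaller instances can be solved exactly.

For a symmetric matrix $X$ indexed by the vertices, let $D(u,v)=X_{uu}+X_{vv}-2X_{uv}$ and $\cost(X)=\sum_{uv\in E}c_{uv}D(u,v)$. We call $X$ \emph{feasible} if it is positive semidefinite, $0\le X_{uv}\le X_{uu}\le1$ for all $u,v$, $X_{uv}=0$ for all conflicts, and $D$ obeys the triangle inequality. Then $X_{uv}=\langle x_u,x_v\rangle$ for vectors $x_u$ in the unit ball, $D(u,v)=\|x_u-x_v\|^2$, and $|X_{uu}-X_{vv}|\le D(u,v)$. Let $J_S=\mathbf 1_S\mathbf 1_S^{T}$. A sum of matrices $J_S$ over disjoint conflict-free sets $S$ is feasible. \emph{Lengths} for $X$ are numbers $\ell_{uv}>0$ with $\ell_{uv}\ge D(u,v)$ for $uv\in E$, and $\vol(\ell)=\sum_ec_e\ell_e$.

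For a probability distribution $\nu$ and $h>0$, let $\Ent(h)=\E_\nu[h\ln h]-\E_\nu[h]\ln\E_\nu[h]\ge0$. Eigenvectors and matrix exponentials are computed to polynomially many bits. The estimates involving them have enough slack for this, and we suppress the rounding errors.

\section{Low-dimensional decompositions}

This section proves the decomposition, Lemma~\ref{lem:decomp}. We first make the vectors smooth, and then find a weighting of the vertices under which smooth maps have low dimension.

\subsection{Smoothing the vectors}

The first lemma is a form of the structure theorem of~\cite{ARV}. The use of Gaussian maxima and their concentration comes from~\cite{ARV,Lee,Rothvoss}. We give a proof of the form we need.

\begin{lemma}\label{lem:smooth}
Let $X$ be feasible and $\gamma>0$. In a Hilbert space containing the vectors $x_u$, there are vectors $z_u$ such that, for all $u$ and $v$,
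\[
\|z_u-x_u\|\le\gamma\qquad\text{and}\qquad\|z_u-z_v\|\le\frac{2\sqrt L}{\gamma}\,D(u,v).
\]
\end{lemma}
\begin{proof}
Let $g$ be a standard Gaussian vector. We work in the space of square-integrable functions of $g$, and identify $x_u$ isometrically with $\langle g,x_u\rangle$. Let $s=2\sqrt L/\gamma$, and define
\[
F_u(g)=\max_v\big(\langle g,x_v\rangle-sD(u,v)\big),\qquad z_u=F_u-\E F_u .
\]
The triangle inequality gives $|F_u-F_v|\le sD(u,v)$ pointwise, so $\|z_u-z_v\|\le sD(u,v)$.

Fix $u$, and let $w=w(g)$ attain the maximum in $F_u$. The function $F_u-\langle g,x_u\rangle$ is Lipschitz, with gradient $x_w-x_u$ almost everywhere. The Gaussian Poincar\'e inequality $\operatorname{Var}F\le\E\|\nabla F\|^2$ therefore gives $\|z_u-x_u\|^2\le\E D(u,w)$.

Let $Z$ be the maximum of $0$ and the standard Gaussians $\langle g,x_v-x_u\rangle/\|x_v-x_u\|$, over $x_v\ne x_u$. Since $w$ is at least as good a choice as $u$, we have
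\[
sD(u,w)\le\langle g,x_w-x_u\rangle\le Z\sqrt{D(u,w)},
\]
so $D(u,w)\le Z^2/s^2$. Finally $\Pr[Z^2>t]\le Ne^{-t/2}$, whence $\E Z^2\le2L+2\le4L$.
\end{proof}

\subsection{Localising the graph}

Consider a graph on a vertex set $U$, with masses $m_u>0$ and edge conductances $\kappa_{uv}>0$. A \emph{weighting} is a function $f\colon U\to\R_{>0}$ for which $\nu_u=m_uf_u^2$ is a probability distribution. Define
\[
\cE(f)=\sum_{uv}\kappa_{uv}(f_u-f_v)^2,\qquad
\cE_f(g)=\sum_{uv}\kappa_{uv}f_uf_v(g_u-g_v)^2,
\]
summing over edges. Let $\cL$ be the self-adjoint operator on $L^2(\nu)$ with $\langle g,\cL g\rangle_\nu=\cE_f(g)$, with orthonormal eigenfunctions $\varphi_i$ and eigenvalues $\lambda_i$. The matrix $e^{-t\cL}$ is stochastic for $t\ge0$. A vertex $u$ is \emph{heavy} if $\nu_u\ge N^{-2}$.

\begin{lemma}\label{lem:local}
Given $\lambda>0$, we can find in polynomial time a weighting $f$ such that $\cE(f)\le\lambda L/R$ and every heavy vertex $u$ satisfies
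\[
\sum_{i:\,\lambda_i\le\lambda}\varphi_i(u)^2\le M_0:=4e^{2+3R}(2L/R)^R .
\]
\end{lemma}
\begin{proof}
Let $\beta=R/\lambda$ and $b=1+N^2$. We run a local search on the potential
\[
\Phi(f)=\beta\,\cE(f)+H(\nu)\ge0,
\]
where $H(\nu)=-\sum_u\nu_u\ln\nu_u$. We start from the constant weighting, which has $\Phi\le L$. Hence $\cE(f)\le L/\beta$ holds throughout. The moves come from violations of a logarithmic Sobolev inequality.

\begin{claim}\label{claim:move}
Given $g\colon U\to[1,b]$ with $\Ent(g^2)-2\beta\,\cE_f(g)\ge1$, we can decrease $\Phi$ by at least $1/(2b^2)$.
\end{claim}
\begin{proof}[Proof of claim]
Let $g_1=g/(b\sqrt2)$ and $g_2=\sqrt{1-g_1^2}$. The map $a\mapsto\sqrt{1-a^2}$ is $1$-Lipschitz on $[0,1/\sqrt2]$, so $\cE_f(g_2)\le\cE_f(g_1)$. For $j=1,2$, let $p_j=\E_\nu g_j^2$, and consider the weighting $f^j=fg_j/\sqrt{p_j}$ with distribution $\nu^j$. Expanding the definitions and using $g_1^2+g_2^2=1$ gives $p_1+p_2=1$ and
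\begin{align*}
p_1\cE(f^1)+p_2\cE(f^2)&=\cE(f)+\cE_f(g_1)+\cE_f(g_2),\\
p_1H(\nu^1)+p_2H(\nu^2)&=H(\nu)-\Ent(g_1^2)-\Ent(g_2^2).
\end{align*}
These are the IMS localisation formula (see~\cite{Simon}) and the chain rule for entropy. It follows that
\[
p_1\Phi(f^1)+p_2\Phi(f^2)\le\Phi(f)+2\beta\,\cE_f(g_1)-\Ent(g_1^2)\le\Phi(f)-\frac1{2b^2},
\]
and we move to the better of $f^1$ and $f^2$.
\end{proof}

We look for such a function $g$ along the heat flow, using the computation by which Gross derived hypercontractivity~\cite{Gross} (see~\cite{DSC} for finite chains). Let $u$ be heavy and $T=\frac\beta2\ln(2L/R)$. For $0\le t\le T$, set
\[
h_t=e^{-t\cL}(1+\mathbf 1_u/\nu_u),\qquad r(t)=1+e^{2(t-T)/\beta},\qquad F(t)=\ln\|h_t\|_{L^{r(t)}(\nu)} .
\]
Then $1\le h_t\le b$ and $1<r(t)\le r(T)=2$. Hence $g=h_t^{r(t)/2}$ takes values in $[1,b]$. Write $h=h_t$ and $Z=\E_\nu g^2\ge1$. Differentiating,
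\[
F'=\frac{r'}{r^2}\cdot\frac{\Ent(g^2)}Z-\frac{\langle h^{r-1},\cL h\rangle_\nu}Z .
\]
For positive $x,y$, Cauchy--Schwarz applied to $\int_y^xa^{r/2-1}\,da$ gives
\[
(x-y)(x^{r-1}-y^{r-1})\ge\frac{4(r-1)}{r^2}\,(x^{r/2}-y^{r/2})^2 .
\]
We apply this on every edge. As $4(r-1)=2\beta r'$, we obtain, in terms of the variable $\sigma=-1/r(t)$,
\begin{equation}\label{eq:gross}
\frac{dF}{d\sigma}\le\frac{\Ent(g^2)-2\beta\,\cE_f(g)}Z .
\end{equation}

Suppose that $F(T)>F(0)+1$. Since $\sigma$ ranges over an interval of length less than $1/2$, the average slope $dF/d\sigma$ exceeds $2$. Bisect the interval repeatedly, keeping a half with the larger average slope. The second derivative is at most exponential in the bit size of the data, so after polynomially many steps we have a point with slope at least $1$. By~\eqref{eq:gross}, Claim~\ref{claim:move} applies there.

There can be only $O(N^4L)$ moves. Each changes the entries of $f$ by a factor $N^{O(1)}$, so the bit sizes remain polynomial. When no move is found, $F(T)\le F(0)+1$ for every heavy $u$. We have $\E_\nu h_0=2$, $h_0\le b$ and $r(0)-1=R/(2L)$, so
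\[
F(0)\le\ln2+\frac R{2L}\ln b\le\ln2+\frac{3R}2 .
\]
Therefore
\[
\sum_ie^{-2\lambda_iT}\varphi_i(u)^2=\|e^{-T\cL}(\mathbf 1_u/\nu_u)\|_{L^2(\nu)}^2\le e^{2F(T)}\le4e^{2+3R}.
\]
The lemma follows, because $e^{2\lambda T}=(2L/R)^R$.
\end{proof}

\subsection{The decomposition}

Fix $\gamma=1/200$, and let $M=\lceil4M_0/\gamma^2\rceil=(2L/R)^{O(R)}$. We call a vertex set \emph{flat} if there is a subspace $W$ of dimension at most $M$ with $\dist(x_u,W)\le1/10$ for all its members $u$.

\begin{lemma}\label{lem:decomp}
Given a feasible $X$ and lengths $\ell$, we can partition the vertices into flat sets in polynomial time, such that the edges between parts cost $O(L/\sqrt R)\vol(\ell)$. The subspaces are computed as well.
\end{lemma}
\begin{proof}
We remove one part at a time. Let $U$ be the set of remaining vertices, and work in $G[U]$. Isolated vertices become singleton parts. Otherwise, put $m_u=\sum_{e\ni u}c_e\ell_e$ and $\kappa_e=c_e/\ell_e$. It suffices to find a non-empty flat set $S$ with $c(\delta(S))\le O(L/\sqrt R)\,m(S)$, since the masses of the removed sets sum to at most $2\vol(\ell)$.

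Take $f$ and $\nu$ from Lemma~\ref{lem:local}, with $\lambda=4L/\gamma^4$. Then $\cE(f)=O(L^2/R)$. We will use repeatedly that
\begin{equation}\label{eq:mass}
\sum_{uv}c_{uv}\ell_{uv}(f_u^2+f_v^2)=1 .
\end{equation}

\begin{claim}\label{claim:pca}
Some subspace $W$ of dimension at most $M$ has $\E_{u\sim\nu}\dist(x_u,W)^2\le10\gamma^2$.
\end{claim}
\begin{proof}[Proof of claim]
Take the vectors $z_u$ of Lemma~\ref{lem:smooth}, and expand $z_u=\sum_i\varphi_i(u)a_i$ with vector coefficients $a_i$. Then $\sum_i\|a_i\|^2=\E_\nu\|z_u\|^2\le4$. By~\eqref{eq:mass} and $D(u,v)\le\ell_{uv}$,
\[
\sum_i\lambda_i\|a_i\|^2=\sum_{uv}\kappa_{uv}f_uf_v\|z_u-z_v\|^2\le4L/\gamma^2=\gamma^2\lambda .
\]
Hence $z'_u=\sum_{\lambda_i\le\lambda}\varphi_i(u)a_i$ satisfies $\E_\nu\|z_u-z'_u\|^2\le\gamma^2$.

Write $z'_u=A\psi_u$, where $\psi_u=(\varphi_i(u))_{\lambda_i\le\lambda}$ and $A$ has columns $a_i$. By Lemma~\ref{lem:local}, the matrix $\sum_{u\text{ heavy}}\nu_u\psi_u\psi_u^T$ has trace at most $M_0$. Let $Y$ be the span of its top $M$ eigenvectors (or all of them, if there are fewer). The other eigenvalues are at most $M_0/M$. For $W=AY$, this gives
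\[
\sum_{u\text{ heavy}}\nu_u\dist(z'_u,W)^2\le\frac{M_0}M\sum_i\|a_i\|^2\le\gamma^2 .
\]
Passing from $x$ to $z$ to $z'$ to $W$ by the triangle inequality, the heavy vertices contribute at most $(3\gamma)^2$ to $\E_\nu\dist(x_u,W)^2$. The remaining vertices have total probability at most $1/N\le\gamma^2$.
\end{proof}

The best such $W$ is spanned by the top eigenvectors of $\sum_u\nu_ux_ux_u^T$, so we can compute it without knowing the vectors $z_u$. Let $B=\{u\in U:\dist(x_u,W)\le1/20\}$. By Markov's inequality, $\nu(B)\ge9/10$. Define
\[
\chi_u=\max\Big(0,\;1-400\min_{v\in B}D(u,v)\Big),\qquad w_u=f_u^2\chi_u .
\]
If $w_u>0$, then $x_u$ is within distance $1/20$ of some $x_v$ with $v\in B$. So the support of $w$ is flat. Furthermore $\sum_um_uw_u\ge9/10$, and $|\chi_u-\chi_v|\le400\,\ell_{uv}$ on every edge. By Cauchy--Schwarz and~\eqref{eq:mass},
\begin{align*}
\sum_{uv}c_{uv}|w_u-w_v|
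&\le\sum_{uv}c_{uv}|f_u-f_v|(f_u+f_v)+400\sum_{uv}c_{uv}\ell_{uv}f_v^2\\
&\le\sqrt{2\,\cE(f)}+400=O(L/\sqrt R).
\end{align*}
For the level sets $S_\theta=\{u:w_u>\theta\}$, the left-hand side equals $\int_0^\infty c(\delta(S_\theta))\,d\theta$, while $\sum_um_uw_u=\int_0^\infty m(S_\theta)\,d\theta$. Thus some non-empty level set has the required ratio.
\end{proof}

\section{Flat pieces and the local LP}

We now round the solution on a flat piece. In this section, $U$ is a vertex set with masses $m_u>0$, boundaries are taken in $G[U]$, and $\|a\|_m^2=\sum_{u\in U}m_ua_u^2$.

\subsection{The LP relaxation}

Given a guess $Q\subseteq U$, the \emph{local LP} maximises
\[
\sum_{u\in Q}m_u(2p_u-1)-\frac18\sum_{uv}c_{uv}|p_u-p_v|
\]
over $p\in[0,1]^U$, subject to $p_u+p_v\le1$ for every conflict in $U$.

\begin{lemma}\label{lem:lp}
If the local LP has positive value, then we can find in polynomial time a conflict-free set $T\subseteq U$ with $c(\delta(T))<16\,m(T)$.
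\end{lemma}
\begin{proof}
Choose $\theta$ uniformly from $[1/2,1)$, and let $T=\{u:p_u>\theta\}$. This set is conflict-free, and
\[
\E\,c(\delta(T))\le2\sum_{uv}c_{uv}|p_u-p_v|<16\sum_{u\in Q}m_u(2p_u-1)\le16\,\E\,m(T).
\]
It remains to try all level sets.
\end{proof}

\subsection{The separation oracle}

A \emph{cutting plane} for $X$ is a linear functional $\Lambda$ on symmetric matrices such that $\Lambda(X)<0$, while $\Lambda(J_S)\ge0$ for every conflict-free set $S$ of the whole graph.

\begin{lemma}\label{lem:sep}
Let $X$ be feasible with lengths $\ell$, and let $U_0$ be a flat set with $X_{uu}\ge1/2$ for all $u\in U_0$. In time $O^*(2^{O(M)})$ we can find either a cutting plane of polynomial bit size, or a partition of $U_0$ into conflict-free sets that cuts edges of cost at most $32\sum_{e\in E(G[U_0])}c_e\ell_e$.
\end{lemma}
\begin{proof}
Again we remove one part at a time. Let $U\subseteq U_0$ be the remaining set, after removing isolated vertices as singletons, and let $m_u=\sum_{e\ni u}c_e\ell_e$ in $G[U]$. It suffices to find a set $T$ as in Lemma~\ref{lem:lp}, or a cutting plane.

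Let $W$ witness that $U_0$ is flat. Let $\cW\subseteq\R^U$ consist of the functions $u\mapsto\langle a,x_u\rangle$ for $a\in W$, and let $P$ be the orthogonal projection onto $\cW$ with respect to $\|\cdot\|_m$. Let $\rho$ be the linear functional on symmetric matrices with $\rho(aa^T)=\|a|_U-P(a|_U)\|_m^2$ for all vectors $a$. Expanding the vectors $x_u$ in an orthonormal basis that extends a basis of $W$, we see that
\[
\rho(X)\le\sum_{u\in U}m_u\dist(x_u,W)^2\le m(U)/100 .
\]
For a symmetric matrix $Y$, define
\[
\Lambda(Y)=\sum_{uv\in E(G[U])}c_{uv}(Y_{uu}+Y_{vv}-2Y_{uv})+100\,\rho(Y)-4\sum_{u\in U}m_uY_{uu}.
\]
Then $\Lambda(X)\le(\frac12+1-2)\,m(U)<0$. This remains true if we replace $\cW$ by a close rational approximation, and we do so.

Construct a $1/10$-net of the unit sphere of $\cW$, of size $2^{O(M)}$. For every net point $a$ and every level set $Q=\{u:a_u\ge\theta\}$, solve the local LP. If some value is positive, Lemma~\ref{lem:lp} gives the set $T$. Otherwise we return $\Lambda$.

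To see that $\Lambda$ is then a cutting plane, suppose that $\Lambda(J_S)<0$ for a conflict-free set $S$. We may assume $S\subseteq U$, as $\Lambda(J_S)=\Lambda(J_{S\cap U})$. Then
\[
c(\delta(S))<4\,m(S)\qquad\text{and}\qquad\|\mathbf 1_S-P\mathbf 1_S\|_m<0.2\sqrt{m(S)} .
\]
Since $0<\|P\mathbf 1_S\|_m\le\sqrt{m(S)}$, some positive multiple $a$ of a net point has $\|a-\mathbf 1_S\|_m\le0.3\sqrt{m(S)}$. The set $Q=\{u:a_u\ge1/2\}$ is one of our guesses, and
\[
m(Q\mathbin\triangle S)\le4\|a-\mathbf 1_S\|_m^2\le0.36\,m(S).
\]
In the local LP for $Q$, the feasible point $p=\mathbf 1_S$ has value
\[
m(S)-m(Q\mathbin\triangle S)-c(\delta(S))/8>(1-0.36-0.5)\,m(S)>0,
\]
a contradiction.
\end{proof}

Applying Lemma~\ref{lem:sep} to each part from Lemma~\ref{lem:decomp} gives the following.

\begin{corollary}\label{cor:round}
Let $X$ be feasible with all diagonal entries at least $1/2$, and let $\ell$ be lengths. In time $O^*(2^{O(M)})$ we can find either a cutting plane or a partition into conflict-free sets of cost $O(L/\sqrt R)\vol(\ell)$.
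\end{corollary}

\section{The approximation algorithms}

We finish with the round-or-cut method of Carr, Fleischer, Leung and Phillips~\cite{CFLP}. Instances with optimum zero are easily solved in polynomial time, so assume that the optimum is at least $1$. From now on we use the lengths $\ell_{uv}=D(u,v)+1/c(E)$, for which $\vol(\ell)=\cost(X)+1$.

\subsection{\MC}

\begin{proof}[Proof of Theorem~\ref{thm:mc}]
Let $N=n$. Represent a partition into conflict-free sets by the sum of the matrices $J_S$ over its parts. This matrix is feasible, has unit diagonal, and its cost is twice the cost of the partition. For an integer $\tau\ge1$, let $\mathcal P_\tau$ be the convex hull of the matrices of the solutions of cost at most $\tau$.

We run the ellipsoid method on $\mathcal P_\tau$. At a query point $X$, we first test feasibility, the unit diagonal and $\cost(X)\le2\tau$. A failed test gives a separating inequality in polynomial time. If all tests succeed, we apply Corollary~\ref{cor:round}. A cutting plane separates $X$ from $\mathcal P_\tau$. A partition has cost $O(L/\sqrt R)\,\tau$, and we stop and return it.

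The polytope has $0/1$ vertices, so the method ends after polynomially many queries~\cite[Chapter~6]{GLS}. If it receives only separating inequalities, then $\mathcal P_\tau$ is empty. We therefore obtain a partition whenever $\tau$ is at least the optimum. Binary search finds a successful $\tau$ such that $\tau=1$ or $\tau-1$ fails, and this $\tau$ is at most the optimum. The total time is $O^*(2^{O(M)})$.
\end{proof}

\subsection{\ULC}\label{sec:ulc}

We use the standard label-extended graph, which also underlies the reduction to \MC{} of Steurer and Vishnoi~\cite{SV}. It has the $N=nq$ \emph{points} $V\times\Sigma$. Every edge $uv$ has $q$ \emph{copies} $(u,a)(v,\pi_{uv}(a))$, each of cost $c_{uv}$. Two points are in conflict if they lie in the same \emph{fibre} $\{u\}\times\Sigma$. Matrices, lengths and boundaries now refer to this graph.

A labelling of cost $\tau$ is a conflict-free set $S$. The matrix $X=J_S$ has cost $2\tau$ and satisfies
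\begin{equation}\label{eq:fibre}
\sum_{i\in\{u\}\times\Sigma}y_i=1\quad\text{for all }u\in V,\qquad\text{where }y_i=X_{ii}.
\end{equation}
In the other direction, we use the sampling argument of Kleinberg and Tardos~\cite{KT}, as in~\cite{CMM}.

\begin{lemma}\label{lem:sample}
Let $S$ be a random set of points that meets each fibre in exactly one point with probability at least $p$. Using $O(p^{-1}\log n)$ samples of $S$ in expectation, we can find a labelling of expected cost at most $\E\,c(\delta(S))/p$.
\end{lemma}
\begin{proof}
Each vertex takes its label from the first sample that meets its fibre exactly once. For an edge $uv$, consider the first sample that labels $u$ or $v$. If no copy of $uv$ lies in its boundary, then it labels both vertices and satisfies the edge. So the edge is violated with probability at most $\Pr[\delta(S)\text{ contains a copy of }uv]/p$.
\end{proof}

The values $y_i$ may be of very different sizes. The \emph{weighted cost} of a partition of the points is the sum of $c_{ij}(y_i+y_j)$ over the edges $ij$ between parts. We always put the points with $y_i=0$ into singleton parts.

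Group the other points into \emph{buckets} $\{i:t/2<y_i\le t\}$, where $t$ ranges over $2^{\theta+\mathbb Z}$ for a uniform $\theta\in[0,1)$. An edge with $y_i\ge y_j$ and $y_i>0$ is cut with probability at most
\[
\min\big(1,\log_2(y_i/y_j)\big)\le2(y_i-y_j)/y_i\le2D(i,j)/y_i .
\]
So for some $\theta$, which we find by trying the polynomially many different outcomes, the buckets have weighted cost at most $4\cost(X)$.

On the bucket with bound $t$, the matrix $X/t$ is feasible, has diagonal at least $1/2$, and admits the lengths $\ell/t$. Suppose that we partition each bucket at cost $\alpha$ times its volume under $\ell/t$. Since $y_i+y_j\le2t$ inside the bucket, the resulting partition of all points has
\begin{equation}\label{eq:weighted}
\text{weighted cost}\le(4+2\alpha)\vol(\ell).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ulc}]
Run the ellipsoid method and binary search as before, on the convex hull of the matrices $J_S$ of the labellings of cost at most $\tau$. Consider a feasible query $X$ that satisfies~\eqref{eq:fibre} and has cost at most $2\tau$. Apply Corollary~\ref{cor:round} to every bucket. A cutting plane for a bucket is also one for $X$.

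If no cutting plane is found, we have a partition into conflict-free sets, of weighted cost $O(L/\sqrt R)\,\tau$ by~\eqref{eq:weighted}. Give each part $S$ the weight $\omega_S=\min_{i\in S}y_i$, so that $y_i/2\le\omega_S\le y_i$ for $i\in S$. Let $\Omega=\sum_S\omega_S\le n$, and sample a part with probability $\omega_S/\Omega$. By~\eqref{eq:fibre}, each fibre is met exactly once with probability at least $1/(2\Omega)$. The expected boundary is at most the weighted cost divided by $\Omega$. Lemma~\ref{lem:sample} completes the proof.
\end{proof}

\section{Polynomial time approximation}

A flat set contains few pairwise orthogonal vectors, so Lemma~\ref{lem:decomp} effectively shrinks the alphabet to size $O(M)$. We can then use the \emph{orthogonal separators} of Chlamt\'a\v c, Makarychev and Makarychev.

\begin{lemma}[\cite{CMM}]\label{lem:cmm}
Let $X$ be feasible and $k\ge2$. For some $p_0\ge1/\mathrm{poly}(k,N)$, we can sample in time $\mathrm{poly}(k,N)$ a set $S$ such that, for all points $i,j$,
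\begin{enumerate}
\item $\Pr[i\in S]=p_0X_{ii}$;
\item $\Pr[i,j\in S]\le\Pr[i\in S]/k$ if $X_{ij}=0$;
\item $\Pr[S\text{ contains exactly one of }i,j]\le p_0\cdot O(\sqrt{\log N\log k})\,D(i,j)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $\tau$ be the optimum, and set $R=\sqrt{L/\ln L}$. Then $\ln M=O(R\ln L)=o(L)$. By semidefinite programming, find a feasible $X$ satisfying~\eqref{eq:fibre} with $\cost(X)\le2\tau+1$. Form the buckets of Section~\ref{sec:ulc}, and apply Lemma~\ref{lem:decomp} to each of them. By~\eqref{eq:weighted}, we obtain a partition $P_1,\dots,P_r$ of the points, of weighted cost $O(L/\sqrt R)\,\tau$.

Each part contains at most $2M$ points of any one fibre. Indeed, the rescaled vectors of these points are orthogonal, have squared norm at least $1/2$, and lie within $1/10$ of a subspace $W$ of dimension at most $M$. After normalisation, each has a projection onto $W$ of squared norm at least $0.98$. These squared norms sum to at most $\dim W$.

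Sample $S$ from Lemma~\ref{lem:cmm} with $k=4M$, and let $S'$ be its intersection with a uniformly random part. By the first two properties, a point $i$ is the only member of $S'$ in its fibre with probability at least $p_0y_i/(2r)$. Thus each fibre is met exactly once with probability at least $p_0/(2r)$.

An edge $ij$ between two parts lies in $\delta(S')$ with probability at most $p_0(y_i+y_j)/r$. For an edge inside a part, the probability is $O(\sqrt{L\ln M})\,p_0D(i,j)/r$. Lemma~\ref{lem:sample} now gives, in expected polynomial time, a labelling of expected cost
\[
O\big(L/\sqrt R+\sqrt{LR\ln L}\big)\,\tau=O\big(L^{3/4}(\ln L)^{1/4}\big)\,\tau .\qedhere
\]
\end{proof}

\section{Conclusions}

Cutting a semidefinite solution into low-dimensional pieces is cheaper than cutting it into balls, and a local LP can finish the work on each piece. For \MC, this rules out a logarithmic hardness threshold unless NP has quasi-polynomial algorithms, and it gives the ratio $O(\sqrt{\log n})$ in time $O^*(2^{n^\delta})$. For \ULC{} and \GFES{} with polynomially many labels, it gives a sublogarithmic ratio in polynomial time.

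The main open question is whether \MC{} has an $o(\log n)$-approximation in polynomial time. The enumeration in Lemma~\ref{lem:sep} is the only superpolynomial step of our algorithm. It is also open whether the results extend to vertex deletion, and to arbitrary biased graphs given by a membership oracle.

\end{document}
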